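\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem*{rem}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}

\title{\vspace{-0.7cm}The polynomial threshold for hypergraph Erd\H{o}s--Rogers functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $F$ and $G$ be $r$-uniform hypergraphs. A counting argument of He and Nie shows that if $G$ lies in an iterated blowup of $F$, then every $G$-free hypergraph on $n$ vertices has $n^{\Omega(1)}$ vertices spanning no copy of $F$. We prove the converse for all $r$, $F$ and $G$: if $G$ lies in no iterated blowup of $F$, then there are $G$-free hypergraphs on $n$ vertices in which every set of $\exp((\log n)^{1-c})$ vertices spans a copy of $F$, where $c>0$ depends only on $G$. This settles a problem left open by He and Nie.
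\end{abstract}

\section{Introduction}

For $r$-uniform hypergraphs (or {\em $r$-graphs}) $F$ and $G$, the {\em Erd\H{o}s--Rogers function} $f_{F,G}(n)$ is the largest integer $k$ such that every $G$-free $r$-graph on $n$ vertices has $k$ vertices spanning no copy of $F$. When $F$ is a single edge, such a set is an independent set, and $f_{F,G}$ is the inverse of the off-diagonal Ramsey number of $G$ against a clique. The function therefore contains some of the central problems of Ramsey theory.

Erd\H{o}s and Rogers \cite{ErRo} introduced it in 1962 for pairs of complete graphs. It was later studied for pairs of complete hypergraphs by Dudek and Mubayi \cite{DuMu}, and for arbitrary pairs of graphs by Mubayi and Verstra\"ete \cite{MuVe}, among others. For graphs, $f_{F,G}(n)$ is always at least a fixed power of $n$, because a graph with no large clique has an independent set of polynomial size. This fails for $r \ge 3$, where the function can be polylogarithmic or smaller. The first thing to decide about a pair of hypergraphs is thus whether $f_{F,G}(n)$ is polynomial in $n$.

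There is one known reason for polynomial growth. Suppose that $F$ has vertex set $[m]$. To {\em substitute} $F$ for a vertex $v$ of an $r$-graph, replace $v$ by $m$ copies of itself, each with the same link as $v$, and place a copy of $F$ on these $m$ vertices. Repeated substitution leads to the following hypergraphs.

\begin{dfn}
For $j \ge 1$, the {\em iterated blowup} $F^j$ is the $r$-graph on $[m]^j$ in which $r$ words form an edge if, at the first position where they do not all agree, their symbols are distinct and form an edge of $F$. An $r$-graph is {\em $F$-reducible} if it is a subgraph of $F^j$ for some $j$.
\end{dfn}

Note that $F^{j+1}$ is obtained from $F^j$ by substituting $F$ for each vertex in turn. He and Nie \cite{HeNi} proved that $f_{F,G}(n)$ is polynomial whenever $G$ is $F$-reducible. For a single edge $F$, this goes back to Erd\H{o}s and Hajnal \cite{ErHa}. In the other direction, He and Nie showed that $f_{F,G}(n)$ is at most polylogarithmic if $G$ is not $F$-reducible and is $2$-tightly connected, meaning that any two edges are joined by a sequence of edges in which consecutive terms share at least two vertices. They left open whether the converse holds for every $G$. When $F$ is a single triple, the converse had been conjectured by Conlon, Fox, Gunby, He, Mubayi, Suk, Verstra\"ete, and Yu \cite{CFG}, who proved it for $3$-graphs with at most two tight components. Both partial results exploit pairs of vertices that lie in several edges of $G$. In this paper, we prove the converse with no assumption on $r$, $F$ or $G$.

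\begin{thm} \label{thm:main}
Let $F$ and $G$ be $r$-graphs, each having at least one edge. Then $f_{F,G}(n) = n^{\Omega(1)}$ if and only if $G$ is $F$-reducible.
\end{thm}

Our proof gives a quantitative gap. If $G$ has $g$ edges and is not $F$-reducible, then for all large $n$,
\begin{equation} \label{eq:main}
	f_{F,G}(n) \le 2^{2(\log n)^{1-6^{-g}}}.
\end{equation}
Since an independent set spans no copy of $F$, such an upper bound does not follow from the corresponding bound for a single edge. The bound also cannot be made polylogarithmic in general: He, Nie, Wigderson, and Yu \cite{HNWY} found a $3$-graph $G$ for which $f_{F,G}(n) = 2^{\Theta(\sqrt{\log n})}$ when $F$ is a single triple.

As an example, let $G$ be the Fano plane, no two of whose edges share a pair, and let $F$ be the complete $3$-graph on $s$ vertices. An embedding of $G$ into $F^j$ gives a partition of the seven points into at least two and at most $s$ classes, such that every line lies inside a class or meets three classes. Each class is then a point or a line. At most one class is a line, so there are at least five classes. Conversely, the partition into one line and four points shows that $G$ is $F$-reducible when $s \ge 5$. Hence $f_{F,G}(n)$ is polynomial exactly when $s \ge 5$.

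In Section~\ref{sec:pre}, we reduce Theorem~\ref{thm:main} to the construction of certain families of ordered tuples, and prove two auxiliary lemmas. Section~\ref{sec:three} treats hypergraphs $G$ with three edges, where the construction is easiest to see. The general case is in Section~\ref{sec:general}, and Section~\ref{sec:remark} contains some further remarks.

\medskip

\noindent \textbf{Notation}. Throughout, $r \ge 2$, and $F$ is a fixed $r$-graph on $[m]$ with at least one edge. Subgraphs need not be induced. We write $\log$ for the logarithm to base $2$, and $x|_v$ for the restriction of a vector $x$ to a set $v$ of coordinates. The {\em distance} between two random variables is the total variation distance between their distributions. We use two standard tail bounds. A binomial variable with mean $\mu$ is at most $\mu/2$ with probability at most $e^{-\mu/8}$ (Chernoff). A sum of at most $k$ independent variables of mean zero, each ranging in an interval of length one, is at least $a > 0$ with probability at most $e^{-2a^2/k}$ (Hoeffding).

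\section{Preliminaries} \label{sec:pre}

We begin with the known direction of Theorem~\ref{thm:main}, due to He and Nie \cite{HeNi}, and include the short proof.

\begin{lem} \label{lem:lower}
If $G$ is $F$-reducible, then $f_{F,G}(n) = n^{\Omega(1)}$.
\end{lem}
\begin{proof}
Consider an $r$-graph in which every $k$ vertices span a copy of $F$ and every $k'$ vertices span a copy of some $h$-vertex $r$-graph $H$. Fix a vertex $v$ of $H$. A set of $N = k(k')^h$ vertices admits at least $\binom{N}{h} / \binom{k'}{h} \ge (N/k')^h = kN^{h-1}$ embeddings of $H$, so some embedding of $H - v$ extends in at least $k$ ways. The possible images of $v$ span a copy of $F$. Hence every $N$ vertices span the $r$-graph obtained from $H$ by substituting $F$ for $v$.

Starting from $H = F$ and repeating this step, we find a constant $C = C(F,G)$ such that if every $k$ vertices span $F$, then every $k^C$ vertices span $G$. Therefore $f_{F,G}(n) \ge \lfloor n^{1/C} \rfloor$.
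\end{proof}

For the other direction, we place copies of $F$ on a carefully chosen family of tuples. A {\em system} on a set $V$ is a family of ordered $m$-tuples $(x^1, \ldots, x^m)$ of distinct elements of $V$. A map $\varphi : V \to [m]$ {\em splits} such a tuple if $\varphi(x^a) = a$ for all $a \in [m]$. The order matters here, since $F$ need not have any symmetry.

\begin{dfn}
A {\em cut} of a family of tuples is a map $\varphi : V \to [m]$ that splits at least one of the tuples and is constant on each tuple that it does not split. A system is {\em $g$-separable} if each non-empty subfamily of at most $g$ tuples has a cut.
\end{dfn}

For a system $\cT$, let $F[\cT]$ be the $r$-graph on $V$ whose edges are the sets $\{x^a : a \in e\}$, where $(x^1, \ldots, x^m) \in \cT$ and $e$ is an edge of $F$. Every vertex set containing a tuple of $\cT$ spans a copy of $F$ in $F[\cT]$.

\begin{lem} \label{lem:reduction}
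If $\cT$ is $g$-separable, then every subgraph of $F[\cT]$ with at most $g$ edges is $F$-reducible.
\end{lem}
\begin{proof}
We use induction on the number of edges of the subgraph $H$. The claim is clear if there are none. Otherwise, choose for each edge of $H$ a tuple that produces it, and let $\varphi$ be a cut of the chosen tuples. Each edge of $H$ either lies in a fiber of $\varphi$ or is mapped bijectively onto an edge of $F$, and at least one edge is of the second kind. Thus for each $a \in [m]$, the part of $H$ inside $\varphi^{-1}(a)$ has fewer edges than $H$, and has an embedding $\psi_a$ into some $F^j$. Since $F^j$ is a subgraph of $F^{j+1}$, we may use the same $j$ for all $a$. Then $x \mapsto (\varphi(x), \psi_{\varphi(x)}(x))$ embeds $H$ into $F^{j+1}$.
\end{proof}

Our task is therefore to construct $g$-separable systems in which every set of moderate size contains a tuple. The remaining two lemmas of this section are needed for general $g$.

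A {\em fork} in $[m]^\ell$ is an $m$-tuple of words $(y^1, \ldots, y^m)$ that agree outside a single position $p$ and satisfy $y^a_p = a$ for all $a$. Reading the symbol in a fixed position either splits a given fork or is constant on it, so every non-empty family of forks has a cut. At the same time, forks are easy to find in dense sets.

\begin{lem} \label{lem:fork}
Let $\ell \ge m^3 s^2$, and let $Y \subseteq ([m]^\ell)^s$ have density greater than $1 - \frac{1}{2m}$. Then there exist $y^1, \ldots, y^m \in Y$ that form a fork in each of the $s$ components.
\end{lem}
\begin{proof}
Choose a uniformly random fork in each component, independently. The probability that the $a$-th word of a random fork equals a given word $y$ is $m^{-\ell} \cdot \frac{m}{\ell} |\{p : y_p = a\}|$. For uniformly random $y$, the quantity $\frac{m}{\ell} |\{p : y_p = a\}|$ has mean $1$ and variance $\frac{m-1}{\ell}$. Hence the $a$-th word is within distance $\frac{1}{2}\sqrt{m/\ell}$ of uniform, and $y^a$ is within distance $\frac{s}{2}\sqrt{m/\ell} \le \frac{1}{2m}$ of uniform. It follows that $\Prob(y^a \notin Y) < \frac{1}{m}$ for each $a$, and a union bound completes the proof.
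\end{proof}

A {\em subcube} of $\{0,1\}^d$ is obtained by fixing the values of some coordinates. A set of coordinates is {\em active} in a subcube if at least one of them is not fixed. A {\em cell} is a pair $(C,Q)$, where $Q$ is a subcube and $C$ is a non-empty subset of $Q$. We call the elements of $C$ the points of the cell, and call a set of coordinates active in the cell if it is active in $Q$.

A {\em subdivision} of $(C,Q)$ is a list of subcubes $Q_1, \ldots, Q_k \subseteq Q$ covering $C$ such that the sets
\[
	C_i = (C \cap Q_i) \setminus (Q_1 \cup \cdots \cup Q_{i-1})
\]
are non-empty. Its cells are the pairs $(C_i, Q_i)$. If we subdivide each of these cells and concatenate the resulting lists in order, then we obtain a subdivision of $(C,Q)$ whose cells are exactly the new cells.

Given a partition of $[d]$ into blocks, a cell $(C,Q)$ is {\em $\theta$-spread} if for every active block $v$, each value of $x|_v$ is taken by at most $2^{-\theta}|C|$ points $x \in C$. The next lemma is a form of the density-restoring partition of G\"o\"os, Pitassi, and Watson \cite{GPW}.

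\begin{lem} \label{lem:spread}
Fix a partition of $[d]$ into $s$ blocks and a positive integer $\theta$. Every cell has a subdivision into at most $d \, 2^{s\theta}$ cells, each of which is $\theta$-spread.
\end{lem}
\begin{proof}
Let $(C,Q)$ be the cell. We choose subcubes one at a time, as long as the set $C'$ of uncovered points of $C$ is non-empty. Take a maximal family $I$ of blocks for which some assignment to the blocks of $I$ is shared by at least $2^{-\theta|I|}|C'|$ points of $C'$. Such a family exists because the empty family has this property. The next subcube $Q_i$ is obtained from $Q$ by imposing this assignment.

If $v$ is active in $Q_i$, then $v \notin I$. By maximality, each value of $x|_v$ is taken by fewer than $2^{-\theta(|I|+1)}|C'| \le 2^{-\theta}|C_i|$ points of $C_i$. Thus the new cell is $\theta$-spread. Each step covers at least a $2^{-s\theta}$ fraction of the remaining points, and $2^d e^{-d} < 1$, so there are at most $d \, 2^{s\theta}$ steps.
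\end{proof}

\section{Upper bound when $G$ has three edges} \label{sec:three}

Before treating general $g$, we construct $3$-separable systems. This case is not used later, but it shows how the construction works.

A standard method in hypergraph Ramsey theory, used for instance in \cite{CFG, ErHa, HeNi}, is to label pairs of vertices at random and keep the tuples whose pairs are labeled consistently. This controls two tuples at a time. It does not control three tuples that pairwise meet in single vertices. To get further, we take a product of such constructions and allow a tuple to be constant in some coordinates. If three tuples are not constant in exactly the same coordinates, then some coordinate sees only one or two of them, and we can find a cut there. Tuples that are constant in the same coordinates are simply required to be split by a common random map. A single requirement of this kind would be satisfied by no tuple in a set of linear size. However, there are so many possible sets of constant coordinates that no large set can evade all of the corresponding maps.

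\begin{thm} \label{thm:three}
For every sufficiently large integer $t$, there is a $3$-separable system on $2^{t^9}$ vertices such that every set of $2^{3t^8}$ vertices contains one of its tuples.
\end{thm}
\begin{proof}
Define $d = t^3$, $q = 2^{d^2}$, $V = [q]^d$, $M = q^{3t^2}$, and $K = d^4 m^{m^2 d}$. Then $|V| = 2^{d^3} = 2^{t^9}$ and $M = 2^{3t^8}$. For each $i \in [d]$, label each two-element subset of $[q]$ by a random injection from that subset to $[m]$. For each non-empty $D \subseteq [d]$, choose a random map $\lambda_D : V \to [m]$. All choices are uniform and independent. Let $\cT$ consist of the tuples $(x^1, \ldots, x^m)$ for which there is a non-empty set $D \subseteq [d]$, called the {\em support}, satisfying the following conditions.
\begin{itemize}
\item[(i)] The points $x^1, \ldots, x^m$ agree outside $D$.
\item[(ii)] For all $i \in D$ and $a \ne b$, we have $x^a_i \ne x^b_i$, and the $i$-th label of this pair sends $x^a_i$ to $a$ and $x^b_i$ to $b$.
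\item[(iii)] The map $\lambda_D$ splits the tuple.
\end{itemize}

We first check that $\cT$ is $3$-separable. Consider at most three tuples. If they have the same support $D$, then $\lambda_D$ is a cut. Otherwise, some coordinate $i$ lies in exactly one or two of the supports, and we find a cut that depends only on $x_i$. Such a map is constant on every tuple whose support misses $i$, so the case of one support is immediate. If two tuples have $i$ in their supports and share at most one value in this coordinate, then we can split the first and be constant on the second. If they share at least two values, then by (ii) each shared value has the same position in both tuples, and we can split both.

Next we show that condition (ii) is easy to meet. Fix $D$ and disjoint sets $W_1, \ldots, W_m$ of size $K$ whose $mK$ points are pairwise distinct in each coordinate of $D$. We can greedily choose $K^2/m^2$ tuples in $W_1 \times \cdots \times W_m$, no two of which share two points. They satisfy (ii) independently, each with probability at least $m^{-m^2 d}$. Hence all of them fail with probability at most $e^{-Kd^4/m^2}$. There are at most $2^{d + mKd^3}$ choices of $D, W_1, \ldots, W_m$. So with probability $1 - o(1)$, each such choice has a tuple satisfying (ii).

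A {\em sunflower} with support $D \ne \emptyset$ is a set of $k = 2mK$ points that agree outside $D$ and are pairwise distinct in each coordinate of $D$. Call it {\em good} if $\lambda_D$ takes every value at least $K$ times on it. By the previous paragraph, it suffices to show that with probability $1 - o(1)$, every set of $M$ points contains a good sunflower. The Erd\H{o}s--Rado sunflower lemma \cite{ErRa}, applied to the sets $\{(i,x_i) : i \in [d]\}$, states that every set of more than $d! \, k^d = 2^{O(t^6)}$ points contains a sunflower.

Fix a set $U$ of $M$ points. Take a maximal collection of sunflowers in $U$ such that any two with the same support are disjoint. For $x \in U$, let $\cD(x)$ be the set of supports of the chosen sunflowers containing $x$. We claim that
\begin{equation} \label{eq:incidences}
	\sum_{x \in U} |\cD(x)| \ge d^4 M.
\end{equation}
If not, then at least $M/2$ points satisfy $|\cD(x)| \le 2d^4$. A sample of $t^2$ independent random coordinates misses a given set of at least $t^2$ coordinates with probability at most $e^{-t}$. Hence there is a set $E$ of at most $t^2$ coordinates such that, for at least $M/4$ points $x$, the set $E$ meets every member of $\cD(x)$ of size at least $t^2$. Among these points, at least $M/(4q^{t^2})$ agree on $E$. A Hamming ball of radius $t^2$ has at most $2^d q^{t^2}$ points, so we can further select at least $q^{t^2}/2^{d+2} > d! \, k^d$ points at pairwise Hamming distance at least $t^2$. These contain a sunflower whose support $D$ misses $E$ and has size at least $t^2$. None of its points has $D \in \cD(x)$, which contradicts maximality. This proves \eqref{eq:incidences}.

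The collection therefore has at least $d^4 M/k$ sunflowers. They are good independently, and by Chernoff's bound each fails with probability at most $me^{-K/4} \le e^{-K/8}$. So all of them fail with probability at most $e^{-d^4 M/(16m)}$. Since there are at most $2^{d^3 M}$ choices of $U$, the theorem follows.
\end{proof}

\begin{rem}
One would like to repeat this step, with the system just constructed in place of the random pair labels. Separability would then improve by one at each repetition. The difficulty is that we would need a single tuple that works in all factors at once, while the factors can be arbitrarily correlated on $U$. In the next section we overcome this by making each level of the product much finer than the previous one.
\end{rem}

\section{Upper bound for general $G$} \label{sec:general}

Fix a positive integer $g$. In this section, $t$ is an even integer that is sufficiently large in terms of $m$ and $g$.

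\subsection{Blocks and labels}

Let $d = t^{6^g}$ and $s_0 = 1$. For $h = 0, 1, \ldots, g-1$, define
\[
	u_h = t^{6^h}, \quad \theta_h = \frac{d}{u_h}, \quad \textrm{and} \quad s_{h+1} = u_h^4.
\]
The vertex set is $V = \{0,1\}^d$. For $h = 0, 1, \ldots, g$, partition $[d]$ into $s_h$ intervals of equal length, called the {\em blocks of level $h$}. Each partition refines the previous one. The {\em children} of a block of level $h$ are the blocks of level $h+1$ inside it. The unique block of level $0$ is the {\em root}, and the blocks of level at most $g-1$ are {\em internal}.

Write $u = u_{g-1}$, so that $d = u^6$, and note that there are at most $u$ internal blocks. Let $\ell = u^3$ and $A = [m]^\ell$. The numbers $\theta_h$ are decreasing multiples of $8$, and they satisfy
\begin{equation} \label{eq:sizes}
	\theta_h \ge u^5 = d^{5/6} \quad \textrm{and} \quad |A|^u = m^{u^4} \le 2^{\theta_h/8}.
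\end{equation}

For each internal block $v$ and each set $P$ of children of $v$, we will choose a map $\lambda_{v,P} : \{0,1\}^v \to A$. Given a subcube $Q$, let $P_v(Q)$ be the set of children of $v$ that are active in $Q$. This set plays the role of the support in the previous section. For $x \in Q$, the {\em label} of $x$ at $v$ is
\[
	\lambda_v(x,Q) = \lambda_{v,P_v(Q)}(x|_v).
\]

\begin{dfn}
A subcube $Q$ is a {\em witness} for a tuple $(x^1, \ldots, x^m)$ if it contains these points, the root is active in $Q$, and $(\lambda_v(x^1,Q), \ldots, \lambda_v(x^m,Q))$ is a fork for every internal block $v$ that is active in $Q$. Let $\cT$ be the family of tuples that have a witness.
\end{dfn}

The points of such a tuple have distinct labels at the root, so $\cT$ is a system. Its separability does not depend on the choice of the maps.

\begin{lem} \label{lem:separable}
The system $\cT$ is $g$-separable.
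\end{lem}
\begin{proof}
Take a non-empty family of at most $g$ tuples, and fix a witness for each. Say that a tuple {\em uses} a block if the block is active in its witness. A tuple that uses a child of $v$ also uses $v$, and the points of a tuple that does not use $v$ agree on $v$.

Let $h \le g-1$ be the largest level having a block $v$ that is used by at least one and at most $g-h$ of the tuples. The root shows that such a level exists. We claim that $P_v(Q)$ is the same set $P$ for the witnesses $Q$ of all tuples that use $v$. If $h = g-1$, then there is only one such tuple. If $h < g-1$ and the claim fails, then some child of $v$ is used by some but not all of these tuples, which contradicts the maximality of $h$.

The map $x \mapsto \lambda_{v,P}(x|_v)$ sends every tuple using $v$ to a fork, and is constant on the other tuples. Choose one of these forks, and let $p$ be the position at which its words differ. Then the $p$-th symbol of $\lambda_{v,P}(x|_v)$ is a cut.
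\end{proof}

We now choose the maps. Fix an ordering of the internal blocks, and let $\lambda_{<v}(x,Q)$ be the list of labels of $x$ at the internal blocks preceding $v$. For a cell $K = (C,Q)$, write $P_v(K) = P_v(Q)$. Define $\Delta_v(K)$ as the distance between
\[
	\big(\lambda_{<v}(x,Q), \, \lambda_v(x,Q)\big) \quad \textrm{and} \quad \big(\lambda_{<v}(x,Q), \, y\big),
\]
where $x \in C$ and $y \in A$ are uniform and independent. For a subdivision $\cS$ and a point $x$ of one of its cells, let $\cS(x)$ denote that cell.

We cannot make $\Delta_v(K)$ small for every cell, since a cell could consist of points with the same label. The following lemma says that it can be made small on average, provided that the set $P_v$ seen by a typical point is hard to predict.

\begin{lem} \label{lem:labels}
The maps $\lambda_{v,P}$ can be chosen so that the following holds for every internal block $v$, with $\theta = \theta_h$ where $h$ is the level of $v$. Let $(C,Q)$ be a cell in which each value of $x|_v$ is taken by at most $2^{-\theta}|C|$ points. Let $\cS$ be a random subdivision of $(C,Q)$, with any distribution, that always has at most $2^{\theta/4}$ cells. Let $\cS'$ be a copy of $\cS$ and let $x$ be uniform in $C$, all three being independent. If
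\[
	\Prob\big(P_v(\cS(x)) = P_v(\cS'(x))\big) \le d^{-6},
\]
then $\E \, \Delta_v(\cS(x)) \le 1/d$.
\end{lem}
\begin{proof}
Choose all values of all the maps uniformly and independently. We show that a failure of the lemma has a short certificate, and that with positive probability no such certificate exists. Fix $v$, and let $w = 2^{\theta/2}$ and $B = d^4$.

A {\em test} $\tau$ consists of a list of at most $2^{\theta/4}$ subcubes $Q_1, Q_2, \ldots$, together with a set $T(k,\mu) \subseteq A$ for each index $k$ in the list and each list $\mu$ of elements of $A$ indexed by the internal blocks preceding $v$. If $Q_k$ is the first subcube in the list that contains a point $x$, define
\[
	P(\tau,x) = P_v(Q_k) \quad \textrm{and} \quad \psi(\tau,x) = \mathbf{1}\big[\lambda_v(x,Q_k) \in T\big] - \frac{|T|}{|A|},
\]
where $T = T(k, \lambda_{<v}(x,Q_k))$. There are $3^d$ subcubes, so by \eqref{eq:sizes} the logarithm of the number of tests is at most
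\[
	2^{\theta/4}\big(2d + |A|^u\big) \le 2^{\theta/4}\big(2d + 2^{\theta/8}\big) \le \frac{w}{d^3}.
\]

A {\em configuration} consists of points $x_1, \ldots, x_w \in V$ and tests $\tau_1, \ldots, \tau_B$, such that the list of each test covers all of the points. There are at most $2^{dw} \cdot 2^{Bw/d^3} = 2^{2dw}$ configurations. Call $(i,j) \in [w] \times [B]$ {\em fresh} if no other element of $[w] \times [B]$ gives the same pair $\big(x_i|_v, P(\tau_j,x_i)\big)$. The {\em score} of the configuration is the sum of $\psi(\tau_j,x_i)$ over all fresh $(i,j)$.

Fix a configuration, and condition on the maps belonging to all blocks other than $v$. This determines the set $T$ in every term of the score. Distinct fresh pairs read distinct entries of the maps $\lambda_{v,P}$. Hence the terms are independent, have mean zero, and each ranges in an interval of length one. By Hoeffding's bound, the score is at least $\frac{wB}{2d}$ with probability at most $e^{-wB/(2d^2)} = e^{-wd^2/2}$. Since $2^{2dw} e^{-wd^2/2} < 1/u$, we can fix the maps so that for every internal block, every configuration has score less than $\frac{wB}{2d}$.

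Now suppose that $(C,Q)$ and $\cS$ satisfy the hypotheses but $\E \, \Delta_v(\cS(x)) > 1/d$. Turn each outcome of $\cS$, with cells $(C_k,Q_k)$, into a test with the same list of subcubes. To do so, let $T(k,\mu)$ be the set of labels at $v$ whose frequency exceeds $1/|A|$ among the points $x \in C_k$ with $\lambda_{<v}(x,Q_k) = \mu$, and let it be empty if there are no such points. The average of $\psi(\tau,x)$ over $x \in C_k$ is then exactly $\Delta_v((C_k,Q_k))$.

Form a random configuration from $w$ independent uniform points of $C$ and $B$ independent tests of this kind. For each $(i,j)$, we have $\E \, \psi(\tau_j,x_i) > 1/d$. If $(i,j)$ is not fresh, then either $x_{i'}|_v = x_i|_v$ for some $i' \ne i$, or $P(\tau_{j'},x_i) = P(\tau_j,x_i)$ for some $j' \ne j$. This has probability at most
\[
	w 2^{-\theta} + Bd^{-6} = 2^{-\theta/2} + d^{-2} \le \frac{1}{2d}.
\]
Since $|\psi| \le 1$, the expected score exceeds $\frac{wB}{2d}$. This contradicts the choice of the maps.
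\end{proof}

\subsection{Random subdivisions}

Fix maps as in Lemma~\ref{lem:labels}, and a set $U \subseteq V$ of size at least $2^{\theta_0}$. We find a tuple in $U$ by constructing random subdivisions $\cP_0, \ldots, \cP_g$ of the cell $(U,V)$. Let $\cP_0$ consist of this cell alone. For $h = 0, \ldots, g-1$, obtain $\cP_{h+1}$ from $\cP_h$ in two steps.
\begin{itemize}
\item[(1)] Sample $tu_h$ blocks of level $h+1$, uniformly and independently of each other and of all earlier samples. Subdivide every cell of $\cP_h$ by fixing all coordinates in the sampled blocks.
\item[(2)] If $h+1 < g$, then use Lemma~\ref{lem:spread}, with a fixed deterministic rule, to subdivide every resulting cell into cells that are $\theta_{h+1}$-spread with respect to the blocks of level $h+1$.
\end{itemize}
For each $h < g$, every cell of $\cP_h$ is $\theta_h$-spread with respect to the blocks of level $h$. For $h = 0$, this holds because $|U| \ge 2^{\theta_0}$.

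The parameters were chosen so that all the subdivisions made after $\cP_h$ cost much less than the spread of a single block of level $h$.

\begin{lem} \label{lem:count}
For $h < g$, each cell of $\cP_h$ is subdivided into at most $2^{\theta_h/4}$ cells of $\cP_g$.
\end{lem}
\begin{proof}
Consider the passage from $\cP_i$ to $\cP_{i+1}$. The number of coordinates in the sampled blocks is at most
\[
	tu_i \cdot \frac{d}{s_{i+1}} = \frac{t\theta_i}{u_i^2} \le \frac{\theta_i}{t}.
\]
If step (2) takes place, then $s_{i+1}\theta_{i+1} = \theta_i/u_i \le \theta_i/t$. Hence each cell of $\cP_i$ gives at most $d \, 2^{2\theta_i/t}$ cells of $\cP_{i+1}$. The product of these bounds over $i \ge h$ is at most $d^g 2^{2g\theta_h/t}$, which is at most $2^{\theta_h/4}$ by \eqref{eq:sizes}.
\end{proof}

Let $x$ be a uniform point of $U$, independent of the samples, and let $K = \cP_g(x)$ be its final cell.

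\begin{lem} \label{lem:average}
For every internal block $v$,
\[
	\E\Big[\Delta_v(K) \cdot \mathbf{1}[v \textrm{ is active in } K]\Big] \le \frac{1}{d}.
\]
\end{lem}
\begin{proof}
Let $h$ be the level of $v$, and let $\theta = \theta_h$. Condition on the samples used to construct $\cP_h$ and on the cell $(C,Q) = \cP_h(x)$. If $v$ is not active in $Q$, then it is not active in $K$, and there is nothing to prove. So assume that it is active. Then each value of $x|_v$ is taken by at most $2^{-\theta}|C|$ points of $C$.

The remaining samples determine a random subdivision $\cS$ of $(C,Q)$ into cells of $\cP_g$. The point $x$ is uniform in $C$ and independent of $\cS$, and $K = \cS(x)$. By Lemma~\ref{lem:count}, $\cS$ has at most $2^{\theta/4}$ cells. It remains to verify the last hypothesis of Lemma~\ref{lem:labels}.

The probability that $\cS(x)$ has fewer than $2^{-\theta/2}|C|$ points is at most $2^{-\theta/4}$. If it has at least this many points, then they have at least $2^{\theta/2}$ different restrictions to $v$. Hence at least $\theta/2$ coordinates of $v$ are not fixed, and the blocks in $P = P_v(\cS(x))$ cover at least $\theta/2$ coordinates. A random block of level $h+1$ therefore lies in $P$ with probability at least $\frac{\theta}{2d} = \frac{1}{2u_h}$.

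Construct $\cS'$ from independent samples. The $tu_h$ blocks of level $h+1$ sampled for $\cS'$ are inactive in every cell of $\cS'$. So $P_v(\cS'(x)) = P$ is possible only if none of them lies in $P$. Consequently,
\[
	\Prob\big(P_v(\cS(x)) = P_v(\cS'(x))\big)
	\le 2^{-\theta/4} + \Big(1 - \frac{1}{2u_h}\Big)^{tu_h}
	\le 2^{-\theta/4} + e^{-t/2} \le d^{-6},
\]
where the last inequality holds because $d$ is a fixed power of $t$. Lemma~\ref{lem:labels} now bounds the conditional expectation of $\Delta_v(K)$ by $1/d$.
\end{proof}

These lemmas give the system that we need.

\begin{thm} \label{thm:system}
For all $m \ge 2$ and $g \ge 1$, and every sufficiently large even integer $t$, the following holds with $d = t^{6^g}$. There is a $g$-separable system of $m$-tuples on $2^d$ vertices such that every set of at least $2^{d/t}$ vertices contains one of its tuples.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:separable}, it suffices to find a tuple of $\cT$ in the set $U$ fixed above. Since there are at most $u$ internal blocks, Lemma~\ref{lem:average} and Markov's inequality show that
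\begin{equation} \label{eq:good}
	\sum_{v} \Delta_v(K) < \frac{1}{2m}
\end{equation}
with probability at least $1 - 2mu/d$, where the sum is over the internal blocks active in $K$. A cell in which the root is inactive has only one point. By Lemma~\ref{lem:count}, the probability that $K$ is such a cell is at most $2^{\theta_0/4}/|U| \le 2^{-3\theta_0/4}$. We can therefore fix a cell $K = (C,Q)$ with $C \subseteq U$ in which the root is active and \eqref{eq:good} holds.

Let $s$ be the number of internal blocks active in $Q$. For a uniform point of $C$, consider the vector in $A^s$ formed by its labels at these blocks. The labels at inactive blocks are constant on $C$. Replace the $s$ labels by independent uniform elements of $A$, one at a time, from the last to the first. The replacement at $v$ changes the distribution by distance $\Delta_v(K)$. By \eqref{eq:good}, the original vector is at distance less than $\frac{1}{2m}$ from uniform. In particular, the set $Y \subseteq A^s$ of its possible values has density greater than $1 - \frac{1}{2m}$.

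Since $\ell = u^3 \ge m^3 s^2$, Lemma~\ref{lem:fork} gives points $x^1, \ldots, x^m \in C$ whose labels form a fork at every active internal block. Thus $Q$ is a witness for $(x^1, \ldots, x^m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $G$ is $F$-reducible, apply Lemma~\ref{lem:lower}. Otherwise, let $g$ be the number of edges of $G$. Given a large integer $n$, let $t$ be the smallest even positive integer for which $d = t^{6^g}$ is at least $\log n$. Then $d \le 2\log n$. Take the system $\cT$ of Theorem~\ref{thm:system}. By Lemma~\ref{lem:reduction}, the $r$-graph $F[\cT]$ is $G$-free, and every set of at least $2^{d/t}$ of its vertices spans a copy of $F$. Both properties pass to an induced subgraph on $n$ vertices. Since
\[
	\frac{d}{t} = d^{1 - 6^{-g}} \le 2(\log n)^{1 - 6^{-g}},
\]
this proves \eqref{eq:main}, and in particular $f_{F,G}(n) = n^{o(1)}$.
\end{proof}

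\section{Remarks} \label{sec:remark}

The hypergraph $F[\cT]$ depends on $G$ only through its number of edges. It simultaneously avoids every $r$-graph with at most $g$ edges that is not $F$-reducible. Hence Theorem~\ref{thm:main} extends to finite forbidden families: forbidding such a family forces $F$-free sets of polynomial size if and only if one of its members is $F$-reducible.

The copies of $F$ that we find are induced as soon as $g \ge 2$. Indeed, if two tuples share at least two vertices, then a cut of this pair of tuples must split both. So every shared vertex has the same position in the two tuples, and neither tuple adds a new edge inside the other. Thus, when $G$ is not $F$-reducible, there are $G$-free $r$-graphs in which every set of $n^{o(1)}$ vertices spans an induced copy of $F$.

We have not optimized the exponent in \eqref{eq:main}, and Theorem~\ref{thm:main} does not determine the growth of $f_{F,G}(n)$ when it is not polynomial. The results of \cite{HeNi} and \cite{HNWY} show that it can be at most polylogarithmic, and that it can be exponential in a power of $\log n$. It is natural to ask whether anything lies between these two behaviors.

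\begin{ques}
Is it true that for all $r$-graphs $F$ and $G$, either $f_{F,G}(n) \le (\log n)^{O(1)}$ or $f_{F,G}(n) \ge 2^{(\log n)^{\Omega(1)}}$?
\end{ques}

\end{document}
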